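# Souslin trees added by classical forcing notions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which generic objects produce a Souslin tree over every ground model. We prove: (1) a single Laver real adds a Souslin tree, and so does a single Mathias real; (2) under $PFA$, there is no Souslin tree after adding a Miller real; (3) for every regular $\kappa$, a Cohen subset of $\kappa$ adds a $\kappa^+$-Souslin tree, with no assumption on cardinal arithmetic.

## Introduction

Shelah [Sh] discovered that one Cohen real adds a Souslin tree; a short proof was later given by Todorčević [To]. Other reals behave differently. Laver [La 2] showed that there is no Souslin tree after adding a random real to a model of $MA_{\omega_1}$. Carlson and Laver [CL] showed that a Sacks real over a model of $PFA$ even preserves $MA_{\omega_1}$.

Laver, Mathias and Miller forcing add no Cohen reals, and for them the problem has, to our knowledge, remained open. The closest results are due to Brendle [Br]: one Laver or Mathias real adds a dominating family of size $\omega_1$, and two such reals, added successively, force $\diamondsuit$. Hrušák [Hr] obtained the principle $\diamondsuit_{\mathfrak d}$ from one Laver real. However, the usual guessing principles which give Souslin trees are not available after one step. If $MA(\sigma\text{-centered})$ holds and $2^\omega>\omega_1$, all sets of $\omega_1$ reals are meager in the Laver extension [Br, 3.4]. Hence even the principle $\diamondsuit(\mathrm{non}(\mathcal M))$ of [MHD] fails there.

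Section 1 collects what we need about trees and forcing. In section 2 we prove in $ZFC$ that Laver and Mathias forcing add a Souslin tree (Theorem 2.1 and Corollary 2.4). The idea comes from the proof of [Br, Theorem 3.1]. There each countable ordinal is given a procedure for reading the generic real: the next value selects a smaller ordinal, the procedure of that ordinal is run to its end, and then everything starts afresh. Our procedures select points of the tree built so far. The moments at which they start afresh will take the place of a $\diamondsuit$-sequence.

Section 3 shows that an unbounded real is not enough: under $PFA$, Souslin's hypothesis holds in the Miller extension (Theorem 3.1).

In section 4 we turn to uncountable cardinals. For $\kappa=\kappa^{<\kappa}$, a Cohen subset of $\kappa$ is known to add a $\kappa^+$-Souslin tree if there is a suitable morass (Velleman [Ve]) or if $2^\kappa=\kappa^+$ (Brodsky and Rinot [BR]). Theorem 4.1 removes these assumptions.

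**A note for the reader.** The main result is Theorem 2.1. Each of sections 2, 3 and 4 can be read directly after section 1.

**Notation.** Stronger conditions are smaller, and $\breve x$ denotes a name. The length of a sequence $t$ is $lh(t)$, and $t^\frown k$ is its extension by $k$. For a subtree $p$ of $\omega^{<\omega}$, $[p]$ is its set of branches, $p_t$ consists of the members of $p$ comparable with $t$, and $succ_p(t)=\{k;\ t^\frown k\in p\}$. "Almost all" means "all but finitely many".

## 1. Prelude — trees and forcing notions

**1.1. Trees.** Let $\lambda$ be regular and uncountable. A *$\lambda$-Souslin tree* is a tree of size $\lambda$ with no chain and no antichain of size $\lambda$. We omit $\lambda$ if it is $\omega_1$.

A *scheme* is a sequence $\langle b_\alpha;\ \alpha<\gamma\rangle$, where $b_\alpha$ is a partial function from $\alpha$ to $2$, such that
$$\beta\in dom(b_\alpha)\ \Longrightarrow\ b_\beta=b_\alpha\restriction\beta .$$
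It orders $\gamma\times2$ by
$$(\beta,i)<(\alpha,j)\iff b_\alpha(\beta)=i .$$
This is a tree order in which $b_\alpha$ is the set of predecessors of both $(\alpha,0)$ and $(\alpha,1)$. The sets $b_\gamma$ which prolong the scheme are exactly the downward closed chains of this tree.

**1.2. Observation.** *If the tree of a scheme of length $\lambda$ has no antichain of size $\lambda$, it is $\lambda$-Souslin.*

*Proof.* If $X$ is a chain, then $\{(\alpha,1-i);\ (\alpha,i)\in X\}$ is an antichain. ∎

**1.3. Forcing notions.** A subtree $p\subseteq\omega^{<\omega}$ is a *Laver tree with stem $s$* if $s\in p=p_s$ and $succ_p(t)$ is infinite for all $t\in p$ extending $s$. If all these sets are cofinite, we call $p$ a *cofinite tree*. A *pure extension* of $p$ is an extension with the same stem.

For each $t\in\omega^{<\omega}$ let $\mathcal H_t$ be a non-empty family of infinite subsets of $\omega$ which is closed under removing finitely many elements. Let $\mathbb{LA}(\bar{\mathcal H})$ consist of the Laver trees $p$ with $succ_p(t)\in\mathcal H_t$ for all $t\in p$ extending the stem, ordered by inclusion.

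Taking $\mathcal H_t=[\omega]^\omega$ gives Laver forcing $\mathbb{LA}$. Taking for $\mathcal H_t$ a fixed non-principal ultrafilter $\mathcal U$ gives $\mathbb{LA}_{\mathcal U}$. Laver forcing relative to any free filter, or to its positive sets, is also of this form. Note that the intersection of a condition with a cofinite tree having the same stem is again a condition.

Mathias forcing $\mathbb M$ is equivalent to $P(\omega)/fin\star\mathbb M_{\breve{\mathcal U}}$, where $\breve{\mathcal U}$ is the generic Ramsey ultrafilter [Ma]. For Ramsey $\mathcal U$, the forcings $\mathbb M_{\mathcal U}$ and $\mathbb{LA}_{\mathcal U}$ are equivalent [JS]; see also [Br, 1.1].

Miller forcing $\mathbb{MI}$ [Mi] consists of the non-empty subtrees of $\omega^{<\omega}$ in which every node has either one or infinitely many immediate successors, and extends to a node of the latter kind (a *splitting node*). The stem is the shortest splitting node.

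We need the usual fusion argument of [La 1] in the following form.

**1.4. Lemma.** *Let $p\in\mathbb{LA}(\bar{\mathcal H})$, and assign to each $t\in\omega^{<\omega}$ finitely many open sets of conditions. There is a pure extension $q$ of $p$ with the following property. If $t\in q$ extends the stem, $E$ is assigned to $t$, and $q_t$ has a pure extension in $E$, then $q_t\in E$. Moreover, $\mathbb{LA}(\bar{\mathcal H})$ preserves $\omega_1$.*

*Proof.* We work upwards from the stem, to which we attach $p$. Suppose a condition with stem $t$ has been attached to $t$. Go through the sets assigned to $t$, passing each time to a pure extension in the set if there is one. Call the result $r^t$, and attach $(r^t)_{t^\frown k}$ to each $t^\frown k\in r^t$. The nodes reached in this way form a condition $q$ with $succ_q(t)=succ_{r^t}(t)$ and $q_t\le r^t$. It is as required.

Given names $\breve\gamma_n$ for ordinals, assign to $t$ the sets of conditions deciding $\breve\gamma_n$, for $n\le lh(t)$. Any value forced for $\breve\gamma_n$ below the resulting $q$ is then forced by one of the countably many $q_t$. ∎

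## 2. The subject — Laver and Mathias reals add Souslin trees

**2.1. Theorem.** *Every forcing notion $\mathbb{LA}(\bar{\mathcal H})$ adds a Souslin tree.*

*Proof.* Say that $t\in\omega^{<\omega}$ *secures* a Borel set $B\subseteq\omega^\omega$ if $[H]\subseteq B$ for some cofinite tree $H$ with stem $t$. Such an inclusion is $\Pi^1_1$, so it persists in forcing extensions. We also speak of securing a Borel statement about a variable $f\in\omega^\omega$. There are three rules.

- **(S1)** The sets secured by $t$ are closed under finite intersections.
- **(S2)** If $t$ secures $B$, then $t^\frown k$ secures $B$ for almost all $k$.
- **(S3)** Suppose each $s\supsetneq t$ with $s(lh(t))\ge n$ secures a set $B_s$. Then $t$ secures "$f\in B_{f\restriction m}$ for all $m>lh(t)$".

The first two are clear. For (S3), let $H^s$ witness that $s$ secures $B_s$. Define $H$ with stem $t$ by $succ_H(t)=\omega\setminus n$ and
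$$succ_H(s)=\bigcap\{succ_{H^r}(s);\ t\subsetneq r\subseteq s\}\qquad(t\subsetneq s\in H).$$
These are finite intersections, so $H$ is a cofinite tree. Also $H_s\subseteq H^s$ whenever $t\subsetneq s\in H$.

Call $D\subseteq\omega^{<\omega}$ *large* if every Laver tree has a node in $D$ which extends its stem.

We shall construct a scheme $\langle b^f_\alpha;\ \alpha<\omega_1\rangle$ for every $f\in\omega^\omega$, with tree order $<_f$, and a set $C_t\subseteq\omega_1\times2$ for every $t\in\omega^{<\omega}$, so that:

1. the set $\{f;\ w<_fv\}$ is Borel, for all $w,v$;
2. if $v,w\in C_t$, then $t$ secures "$v$ and $w$ are $\le_f$-comparable";
3. the set $\{t;\ v\in C_t\}$ is large, for all $v$.

The construction is by recursion on $\alpha$. At stage $\alpha$ we define $b^f_\alpha$ and a set of *marked* sequences. We then put
$$(\alpha,i)\in C_t\iff t\text{ is marked and the number of marked }s\subsetneq t\text{ is congruent to }i\bmod 2 .$$
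In particular $C_t$ never contains both $(\alpha,0)$ and $(\alpha,1)$.

For $\alpha=0$ let $b_0^f=\emptyset$ and mark all sequences.

Let $\alpha>0$. By recursion on $lh(t)$ we define a *pointer* $u(t)\in\alpha\times2$, beginning with $u(\langle\rangle)=(0,0)$. We mark $t$ iff $u(t)\in C_t$.

- If $t$ is not marked, let $u(t^\frown k)=u(t)$ for all $k$.
- If $t$ is marked, list the countable set $C_t\cap(\alpha\times2)$ as $w_0,w_1,\dots$, with $w_0=u(t)$ and repetitions allowed. Given $k$, let $j\le k$ be largest such that $t^\frown k$ secures "$\{w_0,\dots,w_j\}$ is a chain". Note that $j=0$ qualifies. Let $u(t^\frown k)$ be the member of $\{w_0,\dots,w_j\}$ with the largest first coordinate.

The pointers have two properties:

- **(a)** every $s^\frown k$ secures "$u(s)\le_fu(s^\frown k)$";
- **(b)** if $t$ is marked and $w\in C_t\cap(\alpha\times2)$, then $t^\frown k$ secures "$w\le_fu(t^\frown k)$" for almost all $k$.

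Property (a) is immediate. For (b), let $w=w_j$. By requirement 2 below $\alpha$ and (S1), $t$ secures that $\{w_0,\dots,w_j\}$ is a chain. By (S2), so does $t^\frown k$ for almost all $k\ge j$.

Now put
$$b^f_\alpha=\{w\in\alpha\times2;\ w\le_fu(f\restriction n)\text{ for almost all }n\}.$$
This set is downward closed. It is a chain, because any two of its elements have a common upper bound in a tree. So it prolongs the scheme, and requirement 1 is preserved.

**2.2. Claim.** *Requirements 2 and 3 are preserved at stage $\alpha$.*

*Proof of Claim.* For 2, let $(\alpha,i)\in C_t$ and $w\in C_t\cap(\alpha\times2)$. Then $t$ is marked. Apply (S3), using the statements in (b) at the immediate successors of $t$ and those in (a) at all longer sequences. We find that $t$ secures
$$w\le_fu(f\restriction(lh(t)+1))\le_fu(f\restriction(lh(t)+2))\le_f\cdots .$$
Hence it secures $w\in b^f_\alpha$, that is, $w<_f(\alpha,i)$.

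For 3, we first check that the set of marked sequences is large. This is trivial for $\alpha=0$. Otherwise let $p$ be a Laver tree with stem $s$. By requirement 3 for $u(s)$, there is $t\in p$ with $s\subseteq t$ and $u(s)\in C_t$. Either some $r$ with $s\subseteq r\subsetneq t$ is marked, or $u(t)=u(s)$ and $t$ itself is marked.

Now take a marked $t\in p$ extending the stem, and some $t^\frown k\in p$. Let $t'$ be a shortest marked node of $p$ extending $t^\frown k$. It has exactly one more marked proper initial segment than $t$. So one of $C_t$, $C_{t'}$ contains $(\alpha,0)$, and the other contains $(\alpha,1)$. ∎

This completes the construction. The pointers and the sets $C_t$ lie in the ground model, and the recursion defining $b^f_\alpha$ from the pointers can be carried out for a real $f$ in any extension. Let $\breve T$ name the tree obtained from the generic real. By 1.2 and 1.4, the following claim finishes the proof.

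**2.3. Claim.** *It is forced that every antichain of $\breve T$ is countable.*

*Proof of Claim.* Suppose $p$ forces that $\breve X$ is an antichain. Apply 1.4, assigning to $t$ the open set
$$E_t=\{r;\ r\Vdash w\in\breve X\text{ for some }w\in C_t\}.$$
Let $q\le p$ be the result. Whenever $t\in q$ extends the stem and $q_t\in E_t$, choose $w_t\in C_t$ with $q_t\Vdash w_t\in\breve X$. We show that $q$ forces every element of $\breve X$ to be one of the countably many $w_t$.

Let $r\le q$ force $v\in\breve X$. By requirement 3 there is $t\in r$, extending the stem of $r$, with $v\in C_t$. Then $r_t$ is a pure extension of $q_t$ which lies in $E_t$. So $w_t$ is defined, and $r_t$ forces both $v$ and $w_t$ into $\breve X$.

By requirement 2, some cofinite tree $H$ with stem $t$ secures that $v$ and $w_t$ are comparable. The condition $r_t\cap H$ forces that they are comparable members of an antichain. Therefore $v=w_t$. ∎ ∎

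**2.4. Corollary.** *Each of the following adds a Souslin tree:*

*(a) Laver forcing $\mathbb{LA}$;*

*(b) $\mathbb{LA}_{\mathcal U}$ for any non-principal ultrafilter $\mathcal U$, and $\mathbb M_{\mathcal U}$ for any Ramsey ultrafilter $\mathcal U$;*

*(c) Mathias forcing $\mathbb M$.*

*Proof.* Parts (a) and (b) follow from 2.1 and 1.3. For (c), apply (b) in the extension by $P(\omega)/fin$. ∎

We add two comments. First, a Laver real has minimal degree [Gr]. So Souslin's hypothesis can always be destroyed by a real of minimal degree, even over a model of $PFA$.

Second, $\mathbb{LA}_{\mathcal U}\star\breve T$ is $\sigma$-centered. Indeed, the pairs $(p,v)$ with $v\in C_{stem(p)}$ are dense by requirement 3, and those with a given stem are centered by requirement 2. Since $\mathbb{LA}_{\mathcal U}$ adds no Cohen real when $\mathcal U$ is Ramsey, one is led to ask:

**2.5. Question.** *Does every atomless $\sigma$-centered forcing notion add a Souslin tree?*

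## 3. Inversion — a Miller real need not add one

The proof of 2.2 split a large set into two large sets. A Miller tree, on the other hand, can be thinned out until all its splitting nodes lie on one side of a given partition. This difference turns out to be decisive.

**3.1. Theorem.** *Assume $MA_{\omega_1}$, and assume that every tree of size and height $\omega_1$ has at most $\omega_1$ uncountable branches. Then Miller forcing forces that there are no Souslin trees.*

Both assumptions follow from $PFA$; the second is a theorem of Baumgartner [Ba].

*Proof.* We use two known results. The first is due to Baumgartner, Malitz and Reinhardt [BMR].

**3.2. Lemma.** *In a tree without uncountable chains, every uncountable family of pairwise disjoint finite sets has two members $x,y$ such that each point of $x$ is incomparable with each point of $y$.* ∎

For the second we recall the setting of [Br, section 5]. A sequence $\bar P=\langle P_t;\ t\in\omega^{<\omega}\rangle$ is *good* if each $P_t$ is an infinite set of proper extensions of $t$ with pairwise different values at $lh(t)$. Let $T_t(\bar P)$ be the Miller tree whose splitting nodes form the least set which contains $t$ and, together with any $s$, all of $P_s$.

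Write $\bar P\le\bar Q$ if $T_t(\bar P)\le T_t(\bar Q)$ for all $t$. Write $\bar P\le^*\bar Q$ if $\bar P'\le\bar Q$ for some good $\bar P'$ obtained from $\bar P$ by finite changes in finitely many of the $P_t$.

**3.3. Lemma.** (Goldstern, Johnson and Spinas [GJS]; see [Br, 5.3].) *The relation $\le^*$ is transitive. Under $MA_{\omega_1}$, every $\le^*$-decreasing sequence of good sequences of length at most $\omega_1$ has a lower bound.* ∎

Suppose some condition forces that $\breve\prec$ is a Souslin tree order on $\omega_1$. By the homogeneity of $\mathbb{MI}$ we may take this condition to be trivial. Enumerating the tree level by level, we may also assume that $\alpha\mathrel{\breve\prec}\beta$ implies $\alpha<\beta$.

For a splitting node $t$ of a Miller tree $S$, let $S_{t,n}$ be the union of the trees $S_{t^\frown k}$ with $k\ge n$ and $t^\frown k\in S$.

**3.4. Claim.** *There is $S\in\mathbb{MI}$ such that for all $\alpha,\beta<\omega_1$ and all splitting nodes $t$ of $S$, some $S_{t,n}$ decides "$\alpha\mathrel{\breve\prec}\beta$".*

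*Proof of Claim.* Any statement $\theta$ is decided by a pure extension of a given condition: decide it above each immediate successor of the stem, and keep infinitely many successors where the decisions agree.

Given a good $\bar P$, we next find $\bar Q\le\bar P$ such that every $T_t(\bar Q)$ decides $\theta$. Proceed by recursion on $lh(t)$. If $t$ is not a splitting node of a tree chosen earlier, choose a pure extension of $T_t(\bar P)$ deciding $\theta$. Remove from it the finitely many immediate successors of $t$ which lie in trees chosen at proper initial segments of $t$. In the end every $t$ is a splitting node of exactly one chosen tree. Let $Q_t$ be the set of next splitting nodes above $t$ in that tree.

By 3.3 we can treat all the statements "$\alpha\mathrel{\breve\prec}\beta$" along a $\le^*$-decreasing sequence, and then take a lower bound $\bar P$. Put $S=T_{\langle\rangle}(\bar P)$. If $\bar P\le^*\bar Q$ and $t$ is a splitting node of $S$, then $S_{t,n}\le T_t(\bar Q)$ for all large $n$. ∎

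Let $Y$ be the set of splitting nodes of $S$. We topologize it by taking the sets of splitting nodes of the $S_{t,n}$ as basic neighborhoods of $t$. Then $Y$ is a Hausdorff space with a countable base and no isolated points. For $t\in Y$ put
$$\alpha\prec_t\beta\iff S_{t,n}\Vdash\alpha\mathrel{\breve\prec}\beta\text{ for some }n .$$
By 3.4, each $\prec_t$ is a tree order on $\omega_1$, and the truth value of $\alpha\prec_t\beta$ is a locally constant function of $t$. A condition below $S$ with stem $t$ is compatible with all $S_{t,n}$. Therefore:

$(*)$ if $r\le S$ has stem $t$ and decides "$\alpha\mathrel{\breve\prec}\beta$", its decision agrees with $\prec_t$.

**3.5. Claim.** *There are a non-empty $R\subseteq Y$ without isolated points and an uncountable $\Gamma\subseteq\omega_1$ such that $\Gamma$ contains no uncountable $\prec_t$-chain for any $t\in R$.*

*Proof of Claim.* List as $\langle(t_\xi,B_\xi);\ \xi<\omega_1\rangle$ all pairs $(t,B)$ where $B$ is an uncountable branch of $\prec_t$. (If there are none, we are done.) Distinct branches of the same $\prec_t$ have countable intersection. So for each $i<\omega_1$ there is a countable $\gamma_i>i$ such that
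$$B_\xi\cap B_\eta\subseteq\gamma_i\quad\text{whenever }\xi,\eta<i,\ t_\xi=t_\eta\text{ and }B_\xi\ne B_\eta .$$

In a Souslin tree uncountably many points have two incomparable extensions. By $(*)$ and local constancy, we can therefore choose ordinals $\delta_i>\gamma_i$ and $\alpha_i^0,\alpha_i^1$, and a non-empty open $O_i\subseteq Y$, such that $\alpha_i^0$ and $\alpha_i^1$ are $\prec_t$-incomparable extensions of $\delta_i$ for all $t\in O_i$. For $e<2$ let
$$E_i^e=\{t_\xi;\ \xi<i\text{ and }\alpha_i^e\in B_\xi\}.$$
Then $E_i^0\cap E_i^1\cap O_i=\emptyset$. Otherwise the two witnessing branches would both contain $\delta_i$, so they would be equal, and would contain both $\alpha_i^0$ and $\alpha_i^1$.

Let $\mathcal D$ be a maximal filter of dense subsets of $Y$. For each $i$ there are $D_i\in\mathcal D$, a basic open $O_i'\subseteq O_i$ and $e_i<2$ with
$$D_i\cap O_i'\cap E_i^{e_i}=\emptyset .$$
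To see this, consider $Z=E_i^0\cup(Y\setminus O_i)$. If $Z\in\mathcal D$, take $D_i=Z$ and $e_i=1$. If not, by maximality there is $D_i\in\mathcal D$ such that $D_i\cap Z$ misses a non-empty open set. As $D_i$ is dense, that open set meets $O_i$. Choose $O_i'$ inside the intersection and let $e_i=0$.

Apply $MA_{\omega_1}$ to the $\sigma$-centered forcing which adds a pseudo-intersection of $\mathcal D$. We get a dense $D\subseteq Y$ such that every $D\setminus D_i$ is finite. On some uncountable $I\subseteq\omega_1$, both $O_i'$ and $D\setminus D_i$ are constant. Let $R=D\cap D_i\cap O_i'$ for $i\in I$, and let $\Gamma=\{\alpha_i^{e_i};\ i\in I\}$.

Suppose $t\in R$ and $\Gamma$ contains an uncountable $\prec_t$-chain. This chain lies in some $B_\xi$ with $t_\xi=t$, and it contains $\alpha_i^{e_i}$ for some $i\in I$ above $\xi$. Then $t\in E_i^{e_i}$, a contradiction. ∎

Fix $t^*\in R$. Let $\mathbb Q$ consist of the pairs $(a,F)$ of finite sets such that $t^*\in a\subseteq R$, $F\subseteq\Gamma$, and $F$ is a $\prec_t$-antichain for all $t\in a$. A condition is extended by enlarging both coordinates.

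This forcing is $ccc$. Given uncountably many conditions, we may assume that $a$ is constant and that the sets $F$ form a $\Delta$-system with root $F_0$. Apply 3.2 to the sets $a\times(F\setminus F_0)$ in the disjoint sum of the trees $(\Gamma,\prec_t)$, $t\in a$. This yields two compatible conditions.

By the $ccc$, some condition forces that uncountably many of the $(\{t^*\},\{\alpha\})$ belong to the generic filter. By local constancy, if $(a,F)\in\mathbb Q$ and $t\in a$, then every point of $R$ sufficiently close to $t$ can be added to $a$. So $MA_{\omega_1}$ provides a non-empty $R'\subseteq R$ without isolated points and an uncountable $\Gamma'\subseteq\Gamma$ which is a $\prec_t$-antichain for all $t\in R'$.

Each $t\in R'$ has infinitely many extensions in $R'$ with different values at $lh(t)$. Hence there is a Miller tree $S'\le S$ all of whose splitting nodes lie in $R'$. By $(*)$, $S'$ forces that $\Gamma'$ is an antichain. Since $\mathbb{MI}$ preserves $\omega_1$, this contradicts the choice of $\breve\prec$. ∎

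The assumption on branches was used only in 3.5, and we have not been able to remove it.

**3.6. Question.** *Does $MA_{\omega_1}$ alone imply that there is no Souslin tree after adding a Miller real?*

## 4. Augmentation — Cohen subsets of larger cardinals

In [Br, Theorem 2.1], almost disjoint functions let one generic real act on many coordinates independently. We combine schemes with a device of this kind, the theorem of Engelking and Karłowicz [EK]. It says the following. If $\kappa^{<\kappa}=\kappa$, and $F_\alpha$ $(\alpha<\kappa^+)$ are non-empty sets of size at most $\kappa$, then there are $g_\xi\in\prod_\alpha F_\alpha$ $(\xi<\kappa)$ such that every partial choice function of size less than $\kappa$ is contained in some $g_\xi$.

Let $\mathbb C(\kappa)$ be the forcing which adds one Cohen subset of $\kappa$. We present it as the tree of sequences of ordinals below $\kappa$ of length less than $\kappa$.

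**4.1. Theorem.** *For every infinite regular $\kappa$, $\mathbb C(\kappa)$ forces that there is a $\kappa^+$-Souslin tree.*

*Proof.* The forcing $\mathbb C(\kappa)$ is equivalent to its own two-step iteration, and the first step forces $\kappa^{<\kappa}=\kappa$. So we may assume that this equality holds in the ground model. Then $\mathbb C(\kappa)$ has size $\kappa$ and preserves cardinals.

Let $F_\alpha$ be the set of partial functions from $\alpha$ to $2$ of size less than $\kappa$, and fix functions $g_\xi$ as above. To each condition $p$ we attach a scheme $\langle b^p_\alpha;\ \alpha<\kappa^+\rangle$ with $b^p_\alpha\in F_\alpha$, in such a way that $b^p_\alpha$ grows when $p$ is extended. Start with $b^{\langle\rangle}_\alpha=\emptyset$, and take unions at limit lengths. An increasing union of schemes is a scheme, and the sizes stay below $\kappa$ by regularity.

For $q=p^\frown\xi$ we define $b^q_\alpha$ by recursion on $\alpha$. Consider the tree given by $\langle b^q_\beta;\ \beta<\alpha\rangle$.

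- If $g_\xi(\alpha)$ is a downward closed chain of this tree and contains $b^p_\alpha$, let $b^q_\alpha=g_\xi(\alpha)$.
- Otherwise let $b^q_\alpha$ be the downward closure of $b^p_\alpha$ in this tree.

The second clause is legitimate. The new order on $\alpha\times2$ extends the old one, so $b^p_\alpha$ is still a chain. Its downward closure is thus a chain as well, and it has size less than $\kappa$ by regularity.

For a generic filter $G$, the functions $\bigcup_{p\in G}b^p_\alpha$ form a scheme. Suppose its tree has an antichain of size $\kappa^+$. Since there are only $\kappa$ conditions, a single $p$ forces that some ground model set $\{(\alpha,i_\alpha);\ \alpha\in A\}$, with $|A|=\kappa^+$, is an antichain.

For $\alpha\in A$ put $h_\alpha=b^p_\alpha\cup\{(\alpha,i_\alpha)\}$. By the $\Delta$-system lemma there are $\alpha<\beta$ in $A$ such that $h=h_\alpha\cup h_\beta$ is a function. Choose $\xi$ with
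$$g_\xi(\gamma)=h\restriction\gamma\quad\text{for all }\gamma\in dom(h),$$
and let $q=p^\frown\xi$.

We show by induction on $\gamma\in dom(h)$ that $b^q_\gamma=h\restriction\gamma$. By the induction hypothesis, $h\restriction\gamma$ is a downward closed chain in the new order. It contains $b^p_\gamma$, which equals $h_\alpha\restriction\gamma$ or $h_\beta\restriction\gamma$. So the first clause applies.

In particular $b^q_\beta(\alpha)=i_\alpha$. Thus $q$ forces $(\alpha,i_\alpha)<(\beta,i_\beta)$, a contradiction. By 1.2 the tree is $\kappa^+$-Souslin. ∎

For $\kappa=\omega$ this is another proof of Shelah's theorem. For $\kappa=\omega_1$ it shows that the non-existence of $\omega_2$-Souslin trees never survives the addition of one Cohen subset of $\omega_1$, however large $2^{\omega_1}$ may be.
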